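\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ob}{\bar{1}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Tightness from pointwise CR pinching]{Tightness of three-dimensional CR manifolds under pointwise and spectral pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed pseudohermitian 3-manifold is covered by the standard contact 3-sphere if, at each point, its Webster curvature is larger than twice the norm of its torsion. The same holds under a family of spectral conditions, and under an $L^2$ condition involving the CR Yamabe constant. The pointwise and spectral conditions are optimal. The proof uses a sub-Riemannian degeneration of the Seiberg--Witten equations.
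\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Throughout, $(M,\xi)$ is a closed connected contact 3-manifold with a strictly pseudoconvex pseudohermitian structure $(J,\theta)$. We write $R$ for the Webster curvature, $A_{11}$ for the torsion in a unitary frame, and $|A|=|A_{11}|$. Our normalizations are those of \cite{CMY}, and integrals are taken with respect to $\theta\wedge d\theta$. The structure $\xi$ is \emph{overtwisted} if some embedded disc is tangent to $\xi$ along its boundary, and \emph{tight} otherwise. By a theorem of Eliashberg \cite{El}, the standard structure $\hat\xi$ is the only tight one on $S^3$ up to contactomorphism.

Cheng, Malchiodi and Yang \cite{CMY} proved that the pseudo-Einstein critical points of
\[
E(J,\theta)=\int_M (R^2-|A|^2)
\]
are locally homogeneous, and that on $(S^3,\hat\xi)$ they are the Rossi spheres. There the contact structure is given in advance. One would like to recognize $(S^3,\hat\xi)$ itself from the relative size of $R$ and $|A|$, as one recognizes the sphere from its curvature in Riemannian geometry. The study of contact 3-manifolds through $R$ and $A$ goes back to Chern and Hamilton \cite{CH}. Pointwise inequalities $R>2C_0|A|$ were considered by Cao, Chang and Chen \cite{CCC} in connection with the torsion flow. The case $R>2|A|$ is the three-dimensional form of the hypothesis in the CR Lichnerowicz theorem \cite{Gr,LW}.

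Rumin \cite{Ru} obtained vanishing and compactness theorems from conditions that also involve derivatives of the torsion. These do not address tightness. The closest earlier results are the contact sphere theorems of Etnyre, Komendarczyk and Massot \cite{EKM} and of Ge and Huang \cite{GH}. They assume that a compatible Riemannian metric has globally $4/9$-pinched, respectively $1/4$-pinched, sectional curvature. This again constrains the derivatives of the torsion.

Our main result needs only a comparison of $R$ and $|A|$ at the same point.

\begin{theorem}\label{T1}
If $R>2|A|$ at every point of $M$, then the universal cover of $(M,\xi)$ is contactomorphic to $(S^3,\hat\xi)$. In particular $\xi$ is universally tight.
\end{theorem}

No relation between $\min R$ and $\max|A|$ is assumed, and the contact form need not be pseudo-Einstein. The hypothesis does not force $J$ to be embeddable, so there is in general no complex filling from which to deduce tightness. Indeed, the non-embeddable Rossi spheres have $R=1+2s^2$ and $|A|=2|s|\sqrt{1+s^2}$ with $s\neq0$, and they satisfy $R>2|A|$ when $12s^2(1+s^2)<1$.

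Theorem \ref{T1} is the case $\gamma=0$ of the following statement. For $\gamma>0$ it allows the pinching to fail, and even $R$ to be negative, on part of $M$.

\begin{theorem}\label{T2}
Let $0\le\gamma<2$ and $c=\frac{4-\gamma}{2-\gamma}$. Suppose that, for some $k>0$ and all $f\in C^\infty(M)$,
\begin{equation}\label{H}
\int_M \gamma|\nabla_b f|^2+(R-c|A|)f^2\ \ge\ k\int_M f^2 .
\end{equation}
Then the universal cover of $(M,\xi)$ is contactomorphic to $(S^3,\hat\xi)$.
\end{theorem}

Let $Y(J)=\inf_{f\neq0}\|f\|_{L^4}^{-2}\int(4|\nabla_bf|^2+Rf^2)$ be the CR Yamabe constant. The case $\gamma=1$ gives an integral pinching theorem, in the spirit of the conformal sphere theorem of \cite{CGY}.

\begin{corollary}\label{C3}
The same conclusion holds if $3\|(4|A|-R)_+\|_{L^2}<Y(J)$. In particular it holds if $\theta$ is a Yamabe minimizer with $R>0$ and $\int_M(R^2-144|A|^2)>0$.
\end{corollary}

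We do not claim that the constants in the corollary are best possible. Those in the two theorems are.

\begin{theorem}\label{T4}
Let $0\le\gamma<2$ and $c'<\frac{4-\gamma}{2-\gamma}$. Some overtwisted contact structure on $S^3$ carries a pseudohermitian structure that satisfies \eqref{H} with $c'$ in place of $c$.
\end{theorem}

In particular, positivity of $R$ and of the integrand of $E$ does not imply tightness. We leave open the borderline case $R\ge2|A|$.

The proof starts from Taubes' form of the Seiberg--Witten equations \cite{T1,T2}. These depend on a parameter $r>0$ and have a canonical solution. For large $r$ this solution represents the contact invariant in Floer cohomology, which vanishes if $\xi$ is overtwisted. We show that the canonical solution is a cycle for small $r$, and that it survives as $r$ increases because all other solutions have positive energy.

The energy inequality is where the pinching enters. To prove it we make the Reeb direction very long and add a mass term to the Dirac operator. For $\gamma=0$ the resulting operator degenerates to the Folland--Stein operator $\Delta_b-i\sqrt3\,T$. This choice of the mass is what gives the optimal constant. Monopole equations built from the pseudohermitian connection, and adiabatic limits with zeroth order corrections, were studied earlier by Cheng and Chiu \cite{CC} and by Nicolaescu \cite{N1,N2}.

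Section \ref{S2} sets up the equations and states the main estimate, Proposition \ref{P}, which is proved in Section \ref{S3}. Section \ref{S4} deduces Theorem \ref{T2} and Corollary \ref{C3}. The examples of Theorem \ref{T4} are in the Appendix.

\section{Basic formulas and the monopole equations}\label{S2}

\subsection{Commutation relations}
Let $T$ be the Reeb field and $Z_1=(e_1-ie_2)/\sqrt2$ a unitary frame, so that $d\theta=i\theta^1\wedge\theta^{\ob}=e^1\wedge e^2$. We put $A=A_{11}$. For real $f$ we have $\Delta_bf=f_{1\ob}+f_{\ob1}$ and $|\nabla_bf|^2=2|f_1|^2$. The $L^2$ product and norm are denoted by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$.

A real 1-form $\fa$ defines a connection $d+i\fa$ on the trivial line bundle. We write its curvature as
\[
i\,d\fa=B\,\theta^1\wedge\theta^{\ob}+(G\theta^1-\bar G\theta^{\ob})\wedge\theta ,
\]
and we define its \emph{energy} by $\cE=\int B=-\int_M\theta\wedge d\fa$.

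A section has \emph{weight} $j$ if it takes values in this line bundle tensored with the $j$-th power of $(T^{1,0}M)^*$. Subscripts $1,\ob,0$ denote covariant derivatives for the pseudohermitian connection coupled to $\fa$. For $\sigma$ of weight $j$, the relations of \cite{Lee} become
\begin{equation}\label{comm}
\begin{aligned}
\sigma_{1\ob}-\sigma_{\ob1}&=i\sigma_0+(jR-B)\sigma,\\
\sigma_{01}-\sigma_{10}&=A\sigma_{\ob}+(G-jA_{\ob})\sigma,\\
\sigma_{0\ob}-\sigma_{\ob0}&=\bar A\sigma_1-(\bar G-j\bar A_1)\sigma .
\end{aligned}
\end{equation}
Integrating the first one against $\bar\sigma$ gives
\begin{equation}\label{I}
\|\sigma_1\|^2-\|\sigma_{\ob}\|^2=-\langle i\sigma_0,\sigma\rangle-\int(jR-B)|\sigma|^2 .
\end{equation}

From now on we assume \eqref{H} and set
\[
\delta=c-2,\qquad \mu=c+\sqrt{c^2-1}.
\]
Then $\gamma=2\delta/(1+\delta)$ and $\mu^2+1=2c\mu$. Kato's inequality $|\nabla_b|\sigma||^2\le\frac12(|\sigma_1|+|\sigma_{\ob}|)^2$ implies $\gamma|\nabla_b|\sigma||^2\le|\sigma_1|^2+\delta|\sigma_{\ob}|^2$. Hence
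\begin{equation}\label{Q}
Q(\sigma):=\|\sigma_1\|^2+\delta\|\sigma_{\ob}\|^2+\int(R-c|A|)|\sigma|^2\ \ge\ k\|\sigma\|^2 .
\end{equation}
The same bound holds for the form $Q'(\sigma)$ in which $\sigma_1$ and $\sigma_{\ob}$ are exchanged.

\subsection{The equations}
For $0<\lambda\le1$ let $g_\lambda$ be the metric with oriented orthonormal coframe $e^0=\theta/\lambda,\,e^1,\,e^2$. We use the spin$^c$ structure determined by $\xi$, with the conventions of \cite{KM,HT}. A spinor $\psi$ has two components, of weights $0$ and $-1$, and
\[
\cl(e^0)=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\quad
\cl(e^1)=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
\cl(e^2)=\begin{pmatrix}0&i\\i&0\end{pmatrix}.
\]
For $\kappa>1$ define the self-adjoint elliptic operator
\[
D_{\fa,\kappa}=\begin{pmatrix}i\lambda\nabla_0&-\sqrt2\,\nabla_1\\[2pt] \sqrt2\,\nabla_{\ob}&-i\lambda\nabla_0-\dfrac{2}{\kappa\lambda}\end{pmatrix}.
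\]
Without the term $-2/(\kappa\lambda)$, this is the Dirac operator of the pseudohermitian connection. The Riemannian Dirac operator with the same determinant connection differs from the latter by $-\frac14\cl(e^0\wedge de^0)=-\frac1{4\lambda}$ (cf. \cite{N2}). Twisting by $-ie^0/(4\lambda)$ changes this difference into $\operatorname{diag}(0,-\frac1{2\lambda})$. Thus $D_{0,4}$ is the Riemannian Dirac operator of Taubes' canonical connection, the one that annihilates $\psi_0=(1,0)$. Other values of $\kappa$ add a term of order zero.

Let $\tau(\psi)$ be the imaginary 1-form $v\mapsto\langle\cl(v)\psi,\psi\rangle$. For $r>0$ we consider
\begin{equation}\label{SW}
D_{\fa,\kappa}\psi=0,\qquad *\,i\,d\fa=\tau(\psi)-ir\,e^0 .
\end{equation}
For $\kappa=4$ these are Taubes' equations for the contact form $\theta/(2\lambda^2)$, after a constant rescaling of the metric, of $r$ and of $\psi$. The pair $\fc_r=(0,\sqrt r\,\psi_0)$ is always a solution, which we call \emph{canonical}. Solutions are considered up to gauge equivalence. They are \emph{reducible} if $\psi=0$.

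Write $\psi=(\alpha,\frac{\kappa\lambda}{\sqrt2}\beta)$ and
\[
\eps=\tfrac12\kappa\lambda^2,\qquad \rho=|\alpha|^2,\qquad \chi=\eps\kappa|\beta|^2 .
\]
Then $|\psi|^2=\rho+\chi$, and \eqref{SW} reads
\begin{equation}\label{SW2}
i\alpha_0=\kappa\beta_1,\quad \alpha_{\ob}=\beta+i\eps\beta_0,\quad B=r-\rho+\chi,\quad G=-i\kappa\alpha\bar\beta .
\end{equation}
We name the derivatives of $\alpha$ as follows:
\[
a=\alpha_1,\quad b=\alpha_{\ob},\quad w=i\alpha_0,\quad p=a_{\ob},\quad q=b_1 .
\]
With $S=i\bar Aa+\kappa\rho\beta$, equations \eqref{comm} and \eqref{SW2} give
\begin{equation}\label{R}
\begin{gathered}
w=\kappa\beta_1,\qquad b=\beta+i\eps\beta_0,\qquad B_1=-a\bar\alpha-\alpha\bar b+\chi_1,\\
p=q+w-B\alpha,\qquad ia_0=w_1-iAb-\kappa\alpha^2\bar\beta,\qquad ib_0=w_{\ob}-S .
\end{gathered}
\end{equation}

For $r\ge0$, the \emph{linear system} is \eqref{R} with $\alpha=\sqrt r$, $\chi=0$ and all derivatives taken with $\fa=0$. Its unknowns are $a,b,w,\beta$ and a real function $B$. It is satisfied in two situations.

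First, let $(\dot\fa,\dot\alpha,\dot\beta)$ solve the linearization of \eqref{SW2} at $\fc_r$. Put $\zeta=d\dot\alpha+i\sqrt r\,\dot\fa$. Then the linear system holds with $\beta=\dot\beta$, $B=-2\sqrt r\Rea\dot\alpha$ and
\begin{equation}\label{zeta}
(a,b,w)=\bigl(\zeta(Z_1),\zeta(Z_{\ob}),i\zeta(T)\bigr).
\end{equation}
Second, let $r=0$ and $B=0$. Then the second line of \eqref{R} says that the complex 1-form $\zeta$ defined by \eqref{zeta} is closed.

\begin{proposition}\label{P}
Assume \eqref{H}. There is a smooth function $\kappa(r)>1$ of $r\ge0$, equal to $\mu-1$ near $0$ and to $4$ for large $r$, such that the following hold for all sufficiently small $\lambda$, with $\kappa=\kappa(r)$.
\begin{itemize}
\item[(a)] For every $r>0$, each solution of \eqref{SW} other than $\fc_r$ satisfies $\cE>|\kappa'(r)|\,\|\beta\|^2$.
\item[(b)] For small $r>0$, the only irreducible solution is $\fc_r$.
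\item[(c)] For every $r\ge0$, each solution of the linear system has $a=b=w=\beta=0$.
\end{itemize}
\end{proposition}

In (c), if $r>0$ then also $B=0$, by \eqref{R}. So every solution of the linearized equations is an infinitesimal gauge transformation. In other words, $\fc_r$ is nondegenerate for all $r>0$.

\section{Energy estimates: proof of Proposition \ref{P}}\label{S3}

We treat solutions of \eqref{SW} and of the linear system together, calling these the nonlinear and the linear case. Let $\hat B,\hat G$ be the curvature components of the connection used for differentiation. They equal $B,G$ in the nonlinear case and vanish in the linear case. In both cases
\[
\hat B=r-\rho+\chi,\qquad |\hat G|\le\kappa|\alpha||\beta| .
\]
Constants $C$ are independent of $\lambda$, of $r$ and of the solution. We set
\[
\cA=\Rea\int iA\beta\bar a,\quad U=\int\rho|a|^2,\quad V=\int\rho|\beta|^2,\quad X=\Rea\int a\beta\bar\alpha^2 .
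\]

\subsection{Integral identities}
By \eqref{R},
\[
\langle i\beta_0,\beta\rangle+\eps\|\beta_0\|^2=\langle i\beta_0,b\rangle=\langle\beta,ib_0\rangle=-\kappa\|\beta_1\|^2-\kappa V+\int iA\beta\bar a .
\]
Inserting this in \eqref{I} for $\sigma=\beta$, we obtain
\begin{multline}\label{beta}
\|\beta_{\ob}\|^2+(\kappa-1)\|\beta_1\|^2+\eps\|\beta_0\|^2\\
+\int\bigl(R+r+(\kappa-1)\rho+\chi\bigr)|\beta|^2=\cA .
\end{multline}
Likewise, \eqref{I} for $\sigma=a$ and the formula for $ia_0$ give
\begin{equation}\label{aid}
\|a_1\|^2+\int(R-\hat B)|a|^2=\Rea\langle p+w,p\rangle+\Rea\int iAb\bar a+\kappa X .
\end{equation}
Integrating by parts and using the formula for $B_1$, we have for any $\sigma$ of weight $-1$
\begin{equation}\label{Bid}
\begin{aligned}
-\langle p,B\alpha\rangle&=\int(\hat B-\rho)|a|^2-ab\bar\alpha^2+a\bar\alpha\chi_{\ob},\\
-\langle \sigma_1,B\alpha\rangle&=\int(\hat B-\rho)\sigma\bar b-a\sigma\bar\alpha^2+\sigma\bar\alpha\chi_1 .
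\end{aligned}
\end{equation}
In the nonlinear case we may also apply \eqref{I} to $\alpha$. This gives
\begin{equation}\label{alpha}
\|a\|^2=\Rea\langle b+\kappa\beta,b\rangle+\int B\rho .
\end{equation}
Since $\rho=r+\chi-B$, the last term satisfies
\begin{equation}\label{en}
\int B\rho\le r\cE+\tfrac14\|\chi\|^2 .
\end{equation}

\subsection{Large values of $r$}
Let $\kappa$ lie between $\mu-1$ and $4$, and let $r\ge1+2\max|R|$. By \eqref{beta},
\[
\frac r2\|\beta\|^2+\eps\|\beta_0\|^2+\int\chi|\beta|^2\le C\|\beta\|\,\|a\| .
\]
Therefore $\|\beta\|\le C\|a\|/r$ and $\|b\|^2+\|\chi\|^2\le C\|a\|^2/r$.

In the nonlinear case, \eqref{alpha} and \eqref{en} yield $(1-C/r)\|a\|^2\le r\cE$. In the linear case, we compute $\|B\alpha\|^2=\Rea\langle q+w-p,B\alpha\rangle$ from \eqref{Bid} and divide by $r$. We find
\[
\|B\|^2+\|a\|^2=\Rea\langle b+\kappa\beta,b\rangle+\kappa\Rea\int a\beta\le\frac Cr\|a\|^2 .
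\]
Hence there is $r_1$, independent of $\lambda$, such that for $r\ge r_1$ we have $a=0$ in the linear case, and
\begin{equation}\label{large}
\cE\ge\frac{\|a\|^2}{2r}\ge2\|\beta\|^2
\end{equation}
in the nonlinear case.

We now fix a monotone function $\kappa(r)$ with $|\kappa'|\le1$, equal to $\mu-1$ for $r\le r_1$ and to $4$ for large $r$. In the next two subsections $r\le r_1$ and $\kappa=\mu-1$.

\subsection{Bounds uniform in $\lambda$}
Put
\[
\cB^2=\|\beta\|^2+\|\beta_1\|^2+\|\beta_{\ob}\|^2+\eps\|\beta_0\|^2+\int(\rho+\chi)|\beta|^2 .
\]
Since $\kappa-1>\delta$ and $Q'(\beta)\ge k\|\beta\|^2$, identity \eqref{beta} implies $\cB^2\le C\cA$. In particular
\begin{equation}\label{Ba}
\cB\le C\|a\| .
\end{equation}
We shall use Kato's inequality together with the Folland--Stein inequality $\|f\|_{L^4}\le C(\|\nabla_bf\|+\|f\|)$ of \cite{FS}.

\begin{lemma}\label{Lsup}
Let $\eta=\lambda^{1/3}$. In the nonlinear case,
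\[
\cB\le C,\qquad \sqrt\eps\,|\alpha|+\eps|\beta|\le C\eta\quad\text{on }M .
\]
\end{lemma}

\begin{proof}
An integration by parts gives $\cA=-\Rea\int i(A_{\ob}\beta+A\beta_{\ob})\bar\alpha$, so $\cB\le C\|\alpha\|$. Substituting $B=r-\rho+\chi$ in \eqref{alpha}, and noting that $\int\chi\rho=\eps\kappa V$, we get
\[
\|a\|^2+\int|\alpha|^4\le C\|\alpha\|^2 .
\]
Thus $\|\alpha\|$, $\|a\|$ and $\cB$ are bounded, and so are $\|b\|$ and $\|w\|$. It follows that $|\alpha|$ and $\sqrt\eps\,|\beta|$ are bounded in the Sobolev space $W^{1,2}$ of the fixed metric $g_1$, hence in $L^6$. So $f=|\psi|^2$ is bounded in $L^3$.

We apply the Lichnerowicz formula to $D_{\fa,4}$. The scalar curvature of $g_\lambda$ and the curvature of the canonical connection are $O(\lambda^{-2})$. The endomorphism $D_{\fa,4}-D_{\fa,\kappa}$ is $O(\lambda^{-1})$, and its covariant derivative is $O(\lambda^{-2})$. By \eqref{SW}, the curvature of $\fa$ contributes at least $|\psi|^4-r|\psi|^2$. After absorbing the first order term in $|\nabla\psi|^2$, we obtain
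\[
(\Delta_b+\lambda^2T^2)f\ge-C\lambda^{-2}f .
\]
Multiply by $f^{m-1}$ with $m\ge3$, integrate, and discard the term containing $Tf$. The Folland--Stein inequality gives
\[
\|f\|_{L^{2m}}^m\le Cm\lambda^{-2}\|f\|_{L^m}^m .
\]
Iterating with $m=3,6,12,\dots$ yields $\sup f\le C\lambda^{-4/3}$. Hence $\eps f\le C\eta^2$, which is the claim.
\end{proof}

In the linear case $\sqrt\eps\,|\alpha|\le C\eta$ is trivial. The other bounds of the lemma will only be used for terms containing $\chi$ or $\hat G$, which vanish in that case. Set
\[
\cN^2=\|a\|^2+\|a_1\|^2+\|p\|^2+\|q\|^2+U,\qquad z=b-\beta=i\eps\beta_0 .
\]
From \eqref{Ba} and Lemma \ref{Lsup} we have
\begin{equation}\label{err1}
\|z\|+\|\alpha z\|+\|\sqrt\chi\,z\|+\|\chi_1\|+\sqrt\eps\,\|S\|+\eps\|\hat G\beta\|+\eps\|\hat Gb\|\le C\eta\cN .
\end{equation}
Since $\|a\|_{L^4}\le C\cN$ and $\|\beta\|_{L^4}\le C\cB$, we also have
\begin{equation}\label{err2}
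\int\chi(|a|^2+|\beta|^2)\le C\eps\,\cN^2 .
\end{equation}
The difference $q-\beta_1=z_1$ contains a second derivative of $\beta$ and needs a separate argument.

\begin{lemma}\label{Lq}
We have $\|q\|^2\le\|\beta_1\|^2+C\eta\cN^2$.
\end{lemma}

\begin{proof}
Apply \eqref{I} to $b$ and use $ib_0=w_{\ob}-S$ and $-\hat B\le\rho$. This gives
\[
\|b_{\ob}\|^2\le\|q\|^2-\Rea\langle w,q\rangle-\Rea\langle S,b\rangle+\int(\rho-R)|b|^2\le C\cN^2 .
\]
For $\sigma$ of weight $-1$ write $K\sigma=\sigma_{01}-\sigma_{10}=A\sigma_{\ob}+(\hat G+A_{\ob})\sigma$. By the last estimate and \eqref{err1},
\[
\eps\|K\beta\|+\eps\|Kb\|\le C\eta\cN .
\]
Commuting derivatives twice and integrating by parts twice,
\begin{align*}
\langle q,z_1\rangle&=\eps\langle iq_0,\beta_1\rangle+\eps\langle q,iK\beta\rangle\\
&=-\eps\langle ib_0,\beta_{1\ob}\rangle-\eps\langle iKb,\beta_1\rangle+\eps\langle q,iK\beta\rangle .
\end{align*}
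Now $\kappa\beta_{1\ob}=ib_0+S$, so the real part of the first term is at most $\eps\|S\|^2/(4\kappa)$. Thus $\Rea\langle q,z_1\rangle\le C\eta\cN^2$. The lemma follows from
\[
\|q\|^2=\Rea\langle q,\beta_1\rangle+\Rea\langle q,z_1\rangle\le\tfrac12\|q\|^2+\tfrac12\|\beta_1\|^2+C\eta\cN^2 . \qedhere
\]
\end{proof}

\subsection{The main inequality}
We write $\approx$ and $\lesssim$ for equality and inequality up to an error of at most $C\eta\cN^2$. By \eqref{Bid}, \eqref{err1} and \eqref{err2},
\begin{equation}\label{Bapp}
\begin{aligned}
-\Rea\langle p,B\alpha\rangle&\approx r\|a\|^2-2U-X,\\
-\Rea\langle q,B\alpha\rangle\approx-\Rea\langle\beta_1,B\alpha\rangle&\approx r\|\beta\|^2-2V-X .
\end{aligned}
\end{equation}
Since $p=q+w-B\alpha$,
\[
\Rea\langle p+w,p\rangle=\Rea\langle q+2w,q+w\rangle-\Rea\langle p+q+2w,B\alpha\rangle .
\]
Recall that $w=(\mu-1)\beta_1$. Lemma \ref{Lq} and the Cauchy--Schwarz inequality give
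\[
\Rea\langle q+2w,q+w\rangle\lesssim\mu(2\mu-1)\|\beta_1\|^2,\qquad \|q+w\|^2\lesssim\mu^2\|\beta_1\|^2 .
\]
Substituting these relations in \eqref{aid}, we find
\begin{multline}\label{M1}
\|a_1\|^2+\int R|a|^2+3U+2(2\mu-1)V+(\mu+1)X\\
\lesssim\mu(2\mu-1)\|\beta_1\|^2+\cA+2r\|a\|^2+(2\mu-1)r\|\beta\|^2 .
\end{multline}
From $\|p\|^2=\Rea\langle p,q+w\rangle-\Rea\langle p,B\alpha\rangle$ and \eqref{Bapp} we also get
\begin{equation}\label{M2}
\|p\|^2+4U+2X\lesssim\mu^2\|\beta_1\|^2+2r\|a\|^2 .
\end{equation}

We now add \eqref{M1}, $\delta$ times \eqref{M2}, and $\mu^2$ times \eqref{beta}. Using $\mu^2+1=2c\mu$, the terms combine as follows.
\begin{itemize}
\item On the left, $\|\beta_1\|^2$ has coefficient $\mu^2(\mu-2)-\mu(2\mu-1)-\delta\mu^2=\delta\mu^2$.
\item On the right, the torsion term is $2c\mu\cA\le c\int|A|(|a|^2+\mu^2|\beta|^2)$.
\item On the right, the terms in $r$ add up to $2(c-1)r(\|a\|^2-\mu\|\beta\|^2)$.
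\item On the left, $U$ has coefficient $3+4\delta$. The coefficient of $V$ is $2\mu^2+\mu(\mu-2)^2-2\ge2\mu^2$. That of $X$ is $2\mu+\mu^{-1}-3$, which lies in $(0,2\mu)$.
\end{itemize}
Since $2\mu|X|\le\frac12U+2\mu^2V$ and $\frac52+4\delta\ge2(c-1)+\frac12$, we arrive at
\begin{equation}\label{M3}
Q(a)+\mu^2Q'(\beta)+\bigl(2(c-1)+\tfrac12\bigr)U\lesssim2(c-1)r\bigl(\|a\|^2-\mu\|\beta\|^2\bigr).
\end{equation}

It remains to absorb the error. By \eqref{Q}, $\|a\|^2+\|a_1\|^2\le CQ(a)$. Together with \eqref{Ba}, Lemma \ref{Lq} and \eqref{M2}, this gives $\cN^2\le C(Q(a)+U)+C\eta\cN^2$. For small $\lambda$ the error in \eqref{M3} is therefore at most $\frac12(Q(a)+U)$. Using \eqref{Q} once more, we conclude that
\begin{equation}\label{M}
\frac{k}{4(c-1)}\|a\|^2+U\le r\bigl(\|a\|^2-\mu\|\beta\|^2\bigr).
\end{equation}

\subsection{Conclusion of the proof}
If $a=0$, then $\beta=0$ by \eqref{Ba} or by the estimates for large $r$, and hence $b=w=0$.

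In the linear case $U=r\|a\|^2$, so \eqref{M} forces $a=0$ for $r\le r_1$. We already know this for $r\ge r_1$. This proves (c).

Consider the nonlinear case. If $a=0$, then $\alpha$ is parallel and $B\alpha=0$. Either $\alpha=0$ and $\cE=\int r>0$, or $\rho=r$ and the solution is $\fc_r$. For $r\le r_1$ with $r<k/(4c-4)$, inequality \eqref{M} forces $a=0$. This proves (b).

Finally suppose $a\neq0$. For $r\ge r_1$, statement (a) follows from \eqref{large}. For $r\le r_1$ we have $\kappa'=0$. Moreover $\|z\|+\|\chi\|\le C\lambda\|a\|$ by \eqref{Ba}, so \eqref{alpha} and \eqref{en} give
\[
\|a\|^2-\mu\|\beta\|^2\le r\cE+C\lambda\|a\|^2 .
\]
For small $\lambda$, this and \eqref{M} imply $r^2\cE\ge\frac{k}{8(c-1)}\|a\|^2>0$. The proposition is proved. \qed

\section{Proofs of Theorem \ref{T2} and Corollary \ref{C3}}\label{S4}

\subsection{Reduction to the sphere}

\begin{lemma}\label{Lcover}
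Assume \eqref{H} and let $\lambda$ be small. Then $\ker D_{0,\mu-1}=\mathbb C\psi_0$. Moreover, the universal cover of $M$ is diffeomorphic to $S^3$ and satisfies \eqref{H}.
\end{lemma}

\begin{proof}
If $(f,\ast)$ lies in the kernel, then $\zeta=df$ gives a solution of the linear system with $r=0$. The first claim thus follows from Proposition \ref{P}(c).

Let $\zeta^0$ be a closed 1-form. Since $\int\zeta^0(T)=\int_M\zeta^0\wedge d\theta=0$, the spinor $\cl(\zeta^0)\psi_0$ is orthogonal to $\psi_0$. So we can solve $D_{0,\mu-1}\psi=-\cl(\zeta^0)\psi_0$. If $f$ is the first component of $\psi$, then $\zeta=\zeta^0+df$ again gives a solution of the linear system. Hence $\zeta=0$, and $b_1(M)=0$.

Condition \eqref{H} passes to finite covers. To see this, given $f$ on the cover, apply \eqref{H} to the square root of the sum of $f^2$ over the fibres. So every finite cover of $M$ has $b_1=0$. By geometrization and Agol's theorem \cite{Ag}, a closed 3-manifold with infinite fundamental group has a finite cover with $b_1>0$ (see \cite{AFW}). Thus $\pi_1(M)$ is finite, and the universal cover is $S^3$ by Perelman's theorem \cite{MT}.
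\end{proof}

By Eliashberg's theorem, it remains to show that $\xi$ is tight when $M=S^3$. Condition \eqref{H} is open, so we may perturb $\theta$ and assume that all closed Reeb orbits are nondegenerate. We then fix a small $\lambda$. Constants may now depend on $\lambda$, and spinors and forms are measured with $g_\lambda$.

\subsection{Facts from Floer theory}
Write $\psi=\sqrt r\,\varphi$ and $x=(\fa,\varphi)$. In these variables the canonical solution is $\fc=(0,\psi_0)$ for all $r$. The solutions of \eqref{SW} are the critical points of
\[
\cL_r(x)=\frac12\int_M\fa\wedge d\fa+r\int_M\theta\wedge d\fa+r\int_M\langle D_{\fa,\kappa(r)}\varphi,\varphi\rangle\,dv_{g_\lambda}.
\]
In the variable $\Psi=\sqrt{2r}\,\varphi$, this is the Chern--Simons--Dirac functional of \cite{KM} with two perturbations. One is an exact 2-form, and the other is a Hermitian form of order zero in $\Psi$. Both are tame in the sense of \cite[Definition 10.5.1]{KM}.

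We use the following constructions of Kronheimer and Mrowka, with coefficients in $\mathbb Z/2$.

After a further small generic perturbation there is a chain complex $\hat C=C^o\oplus C^u$ \cite[Section 22]{KM}. The summand $C^o$ is generated by the irreducible critical points. The summand $C^u$ is generated by the negative eigenvalues of the Dirac operator at the reducible one. On $C^o$ the differential is $\partial^o_o+\bar\partial^s_u\partial^o_s$, where $\partial^o_o$ counts downward gradient trajectories between irreducibles. On $S^3$ there is a single reducible critical point, and the reducible generators differ by even degrees in the grading of $\bar\partial$. Hence $\bar\partial^s_u=0$.

A path of tame perturbations gives a chain map $\hat m$ between two such complexes \cite[Sections 24--25]{KM}. Its entry between two irreducible generators counts the index zero solutions on $\mathbb R\times M$ that join them. Our path will be a finite combination of fixed tame perturbations with coefficients depending on $s\in\mathbb R$, to which that construction applies without change.

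We also need the vanishing of the contact invariant, in the following form.

\begin{theorem}[Taubes, Hutchings--Taubes, Eliashberg--Yau, Wendl]\label{TT}
Suppose that $\xi$ is overtwisted. For every sufficiently large $r$ there are arbitrarily small generic perturbations of $\cL_r$ for which the cochain dual to the generator near $\fc$ is a coboundary.
\end{theorem}

This is the combination of two known results. First, the class of the empty set in embedded contact homology vanishes for overtwisted structures (\cite[Appendix]{Yau}, \cite[Theorem 2]{We}). So it vanishes in the filtered group $ECH^L$ for some $L$. Second, for large $r$ the irreducible solutions of energy less than $2\pi L$, in Taubes' normalization, span a subcomplex of the dual of $\hat C$. Its cohomology is $ECH^L$, compatibly with increasing $L$ (\cite{T3}, \cite[Sections 2--3]{HT}). When $L$ is below the length of the shortest orbit, this subcomplex has a single generator, which corresponds to the empty set. It is the generator near $\fc$, since $\fc$ has energy zero. See \cite{T4,Ro} for the relation with other definitions of the contact invariant.

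We add a word on conventions. The papers just cited allow a small exact 2-form in the equations, and they do not all subtract the curvature of the canonical connection as \eqref{SW} does. This makes no difference here. That curvature is the sum of a constant multiple of $d\theta$, which only shifts $r$, and of the pseudohermitian curvature form. The latter is exact on $S^3$. In Taubes' normalization of the metric it tends to zero with all derivatives as $\lambda\to0$, so it can be included in the small 2-form.

\subsection{Monotonicity in $r$}
Suppose from now on that $\xi$ is overtwisted. Choose $r_2$ so large that $\kappa(r_2)=4$ and Theorem \ref{TT} applies.

The reducible solution is $\fa=-r\theta$. For small $r$ its Dirac operator is $D_{0,\mu-1}+r\lambda\operatorname{diag}(1,-1)$. By Lemma \ref{Lcover}, the only eigenvalue near zero is $r\lambda+O(r^2)$. We may therefore choose $r_0>0$ so small that this operator is invertible and Proposition \ref{P}(b) holds. For small perturbations of $\cL_{r_0}$, there is then exactly one irreducible critical point $\fc_-$, and it lies near $\fc$. By the description of the differential,
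\begin{equation}\label{cycle}
\hat\partial\fc_-=0 .
\end{equation}

Denote the squared norm of the gradient of $\cL_r$ by
\[
\cG_r(x)=\|{*d\fa}+re^0+ir\tau(\varphi)\|^2+2r\|D_{\fa,\kappa(r)}\varphi\|^2 .
\]

\begin{lemma}\label{Lmono}
There is a constant $C_0$ such that $\partial_r\cL_r(x)\le C_0\,\cG_r(x)$ for all configurations $x$ and all $r\in[r_0,r_2]$.
\end{lemma}

\begin{proof}
At a critical point, a direct computation gives $\partial_r\cL_r=-\cE+\kappa'(r)\|\beta\|^2$, with $\|\beta\|$ as in Section \ref{S2}. By Proposition \ref{P}(a), this is negative unless the critical point is $\fc$.

For an arbitrary configuration, expand $\cG_r$ with the Lichnerowicz formula. The terms pairing $d\fa$ with $\tau(\varphi)$ cancel, and we get
\begin{equation}\label{coer}
\|d\fa\|^2+\|\nabla_{\fa}\varphi\|^2+\|\varphi\|_{L^4}^4\le C(1+\cG_r(x)) .
\end{equation}
In particular $|\partial_r\cL_r|\le C(1+\cG_r)$.

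Suppose that $\partial_r\cL_{r_n}(x_n)>n\,\cG_{r_n}(x_n)$ for a sequence $(r_n,x_n)$. Then $\cG_{r_n}(x_n)\to0$. By \eqref{coer}, the $x_n$ are bounded in $W^{1,2}$ in the Coulomb gauge. A subsequence converges in $L^4$, and hence in $W^{1,2}$ by ellipticity. The limit is a critical point at which $\partial_r\cL_r\ge0$, so it is $\fc$.

Move $x_n$ into the gauge slice through $\fc$. Since $\fc$ is nondegenerate, $\cG_{r_n}(x_n)\ge C^{-1}\|x_n-\fc\|^2_{W^{1,2}}$ for large $n$. On the other hand, $\fc$ is a critical point of every $\cL_r$, with critical value $0$. Thus $\partial_r\cL_r$ vanishes to second order at $\fc$, and $|\partial_r\cL_{r_n}(x_n)|\le C\|x_n-\fc\|_{W^{1,2}}^2$. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $r(s)$ be a smooth nondecreasing function, equal to $r_0$ for $s\ll0$ and to $r_2$ for $s\gg0$. On $\mathbb R\times M$ consider
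\begin{equation}\label{flow}
\partial_s\fa=-\bigl({*d\fa}+re^0+ir\tau(\varphi)\bigr),\qquad \partial_s\varphi=-D_{\fa,\kappa(r)}\varphi .
\end{equation}
In the variable $\Psi$, the second equation acquires the tame term $\frac{\dot r}{2r}\Psi$. So \eqref{flow}, with small generic perturbations, defines a chain map $\hat m$ from the complex at $r_0$ to the complex at $r_2$. At $r_2$ we use the perturbations of Theorem \ref{TT}, and we call $\fc_+$ the generator near $\fc$.

We claim that if $\sup\dot r$ is small, and the perturbations are then chosen small enough, the coefficient of $\fc_+$ in $\hat m(\fc_-)$ is $1$.

The constant path $\fc$ solves \eqref{flow}. Its gauge-fixed linearization is $\partial_s+H_{r(s)}+O(\dot r)$, where $H_r$ is the extended Hessian at $\fc_r$. The operators $H_r$ are self-adjoint and elliptic, and they are invertible for $r\in[r_0,r_2]$ by Proposition \ref{P}(c). Hence the linearization is invertible when $\sup\dot r$ is small. We also require $C_0\sup\dot r\le\frac12$. By Lemma \ref{Lmono}, every solution of \eqref{flow} then satisfies
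\begin{equation}\label{mono}
\frac{d}{ds}\cL_{r(s)}(x(s))=-\cG_r+\dot r\,\partial_r\cL_r\le-\tfrac12\cG_r .
\end{equation}

Take a sequence of perturbations tending to zero, and let $x_n$ be any solutions of the perturbed equations that join $\fc_-$ to $\fc_+$. Outside a fixed compact interval, $x_n$ is a gradient trajectory of the perturbed functional. On that interval, \eqref{mono} holds with $\frac14$ in place of $\frac12$, up to an error tending to zero. Here we use \eqref{coer} and the fact that the gradient of a tame perturbation grows at most linearly in $\|\Psi\|$. The critical values at both ends tend to $\cL_r(\fc)=0$. It follows that the $L^2$ norm over $\mathbb R\times M$ of the perturbed gradient along $x_n$ tends to zero.

By \eqref{coer} and compactness on finite cylinders \cite[Section 10.7]{KM}, every sequence of translates of the $x_n$ subconverges, modulo gauge and on compact sets, to a path of unperturbed critical points. The critical point $\fc$ is isolated, uniformly in $r\in[r_0,r_2]$, and $x_n(s)$ is near $\fc$ for $s\ll0$. So, for large $n$, the path $x_n$ cannot reach the boundary of a given small neighbourhood of $\fc$. Thus $x_n\to\fc$ uniformly in $s$.

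Since the linearization at the constant path is invertible, the inverse function theorem gives exactly one such solution for each small perturbation. It is regular and has index zero. This proves the claim.

By \eqref{cycle}, $\hat m(\fc_-)$ is a cycle. The cochain dual to $\fc_+$ takes the value $1$ on it, so this cochain is not a coboundary. This contradicts Theorem \ref{TT}. Hence $\xi$ is tight, and Theorem \ref{T2} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
For $\gamma=1$ we have $c=3$. By H\"older's inequality, four times the left side of \eqref{H} is
\begin{multline*}
\int\bigl(4|\nabla_bf|^2+Rf^2\bigr)-3\int(4|A|-R)f^2\\
\ge\bigl(Y(J)-3\|(4|A|-R)_+\|_{L^2}\bigr)\|f\|_{L^4}^2 .
\end{multline*}
So \eqref{H} holds. For a Yamabe minimizer with $R>0$ we have $Y(J)=\|R\|_{L^2}$ and $(4|A|-R)_+\le4|A|$, which gives the second statement.
\end{proof}

\section*{Appendix: proof of Theorem \ref{T4}}

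We first describe a family of torus invariant structures. Let $h$ be smooth on $[x_-,x_+]$, positive in the interior, with simple zeros at $x_\pm$. Let $P\ge0$ be smooth and compactly supported in $(x_-,x_+)$. Take solutions $y_1,y_2$ of $y''+Py=0$ with
\[
y_2(x_-)=y_1(x_+)=0,\qquad |y_2'h'|(x_-)=|y_1'h'|(x_+)=2,
\]
and assume that they are linearly independent. On $(x_-,x_+)\times T^2$ put
\[
\theta=y_1d\phi_1+y_2d\phi_2,\quad \theta'=y_1'd\phi_1+y_2'd\phi_2,\quad e^1=\frac{dx}{\sqrt h},\quad e^2=\sqrt h\,\theta' .
\]
Then $d\theta=e^1\wedge e^2$, and $\theta\wedge d\theta$ is a nonzero constant multiple of $dx\wedge d\phi_1\wedge d\phi_2$.

Collapsing the $\phi_2$-circles at $x_-$ and the $\phi_1$-circles at $x_+$ produces $S^3$, and $\theta$ extends to a contact form on it. Near $x_-=0$, the metric $(e^1)^2+(e^2)^2$ on $\xi$ is
\[
\frac1{h'(0)}\Bigl(\frac{dx^2}{x}+4x\,d\phi_2^2\Bigr)
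\]
plus smooth multiples of $dx^2$ and $(x\,d\phi_2)^2$. This is smooth in the coordinate $\sqrt x\,e^{i\phi_2}$, and the same argument applies at $x_+$. So $\theta^1=(e^1+ie^2)/\sqrt2$ defines a smooth pseudohermitian structure on $S^3$.

Since $d\theta'=-P\,dx\wedge\theta$, the structure equations give $\omega_1^1=\frac i2(h'\theta'-Ph\,\theta)$ and
\[
R=\tfrac12(Ph-h''),\qquad |A|=\tfrac12Ph,\qquad \Delta_bv=(hv')'\quad\text{for }v=v(x).
\]
If $y_2$ has an interior zero $x_*$, then $\{x\le x_*,\ \phi_1=0\}$ is an overtwisted disc.

We now choose $h$ and $P$. We may assume $c'>1$. Put $t=1/(2-\gamma)$, so that $c'-1<2t$, and fix $\nu$ with $\frac14<\nu<\frac{t}{2(c'-1)}$. Let $P$ be supported in $[1,N]$, with $0\le P\le\nu/x^2$ and $P=\nu/x^2$ on $[2,N-1]$. For large $N$, every solution of $y''+Py=0$ vanishes somewhere in $[2,N-1]$, because $\nu>\frac14$.

On $[1,N]$ the functions $h=x^{1-t}$, $u=\frac t2x^{-t}$ and $F=\frac t2x^{-1-t}$ satisfy
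\[
-h''=2\gamma u'+2\gamma u^2/h+F .
\]
Extend $F$ smoothly to $\mathbb R$ with a positive lower bound. Extend $u$ by cutting it off very close to $[1,N]$, keeping $\sup|u|$ and $\int|u'|$ bounded. Then extend $h$ as a solution of the last equation. It stays positive on the support of $u$ and is uniformly concave outside it. So it reaches simple zeros $x_-<1$ and $x_+>N$. After multiplying $P$ by a constant slightly less than $1$ if necessary, zero is not a Dirichlet eigenvalue of $y''+Py$ on $[x_-,x_+]$, so $y_1$ and $y_2$ are independent.

The resulting contact structure on $S^3$ is overtwisted. Define $v>0$ by $v'/v=u/h$. It is constant near $x_\pm$, hence smooth on $S^3$, and
\[
\bigl(-\gamma\Delta_b+R-c'|A|\bigr)v=\tfrac12\bigl(F-(c'-1)Ph\bigr)v>0 .
\]
A positive strict supersolution implies \eqref{H} with $c'$ in place of $c$. This proves Theorem \ref{T4}. \qed

\end{document}
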